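# Greedy Decomposition of Overcomplete Symmetric Tensors in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a greedy polynomial-time method that approximately recovers the components of a symmetric $p$-way $n$-dimensional tensor of rank up to $n^{p/2-\alpha}$, for any fixed $\alpha>0$. The components need not be random, generic or smoothed. It is enough that they are incoherent and satisfy a restricted isometry bound. The method also tolerates an arbitrary perturbation of operator norm $n^{-(p-2)/4-\alpha}$. Both exponents match the conjectured computational limits for random instances. The main tool is an interpolation inequality for pseudo-expectations of constant degree.

**Key words.** overcomplete tensor decomposition, constrained deflation, sum of squares, restricted isometry, perturbation analysis

**AMS subject classifications.** 15A69, 68Q25, 90C22

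## 1. Introduction

Let $p\ge3$, and consider a symmetric tensor
$$\mathcal T=\lambda_1v_1^{\otimes p}+\dots+\lambda_rv_r^{\otimes p}\tag{1.1}$$
with nonzero weights $\lambda_i$ and unit components $v_i\in\mathbb R^n$. The method of moments reduces many estimation problems to finding the pairs $(\lambda_i,v_i)$ from a perturbed tensor $\widehat{\mathcal T}=\mathcal T+\mathcal E$ [1].

For orthonormal components, Mu, Hsu and Goldfarb [16, 17] proved that successive best rank-one approximations do this stably. Their *constrained deflation* keeps the input fixed and requires each new vector to have small inner products with the vectors already found. Two restrictions remain. Orthogonality forces $r\le n$, and best rank-one approximation is NP-hard in general [10]. We remove both.

**Overcomplete components.** Fix $\alpha\in(0,1)$. In place of orthogonality we use two deterministic quantities,
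$$\mu:=\max_{i\ne j}|\langle v_i,v_j\rangle|,\qquad K:=\max_{\|x\|=1}\sum_{i=1}^r|\langle v_i,x\rangle|^{p-\alpha},$$
with $\mu=0$ if $r=1$. When $K$ is moderate, the form $\mathcal Tx^{\otimes p}$ can be large only if $x$ is correlated with some component. For frames with the restricted isometry property, $K$ stays moderate up to $r=n^{(p-\alpha)/2}$.

**Relaxed deflation.** At a component, the slice $\widehat{\mathcal T}x^{\otimes p-2}$ is close to a multiple of $xx^\top$. Accordingly, put
$$f(x):=\widehat{\mathcal T}x^{\otimes p},\qquad M(x):=\widehat{\mathcal T}x^{\otimes p-2}-f(x)\,xx^\top,$$
and consider the system
$$\|x\|^2=1,\qquad f(x)^2\ge \tfrac14n^{-2\eta},\qquad \operatorname{tr}M(x)^{2k}\le n^{-k\alpha^2/2}.\tag{1.2}$$
Algorithm 1 applies constrained deflation to a sum-of-squares (SOS) relaxation of (1.2). The constants $k,L,\eta$ depend only on $p$ and $\alpha$ and are fixed in Section 4.

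> **Algorithm 1** (relaxed constrained deflation).
> **Input:** a symmetric tensor $\widehat{\mathcal T}$. Write $X=x^{\otimes k}$ and $\rho=n^{-1/L}$.
>
> 1. Let $\mathcal P$ be the set of degree-$2L$ pseudo-expectations that satisfy (1.2) and $\langle x,\hat v\rangle^2\le1/2$ for every $\hat v$ recorded so far. If $\mathcal P$ is empty, return the recorded pairs.
> 2. Choose $\tilde{\mathbb E}\in\mathcal P$ minimizing $\|\tilde{\mathbb E}XX^\top\|$.
> 3. Repeat the following until $\|\tilde{\mathbb E}'xx^\top\|\ge1-20\sqrt\rho$:
>    - draw a standard Gaussian vector $g\in\mathbb R^{n^k}$;
>    - reshape a top unit eigenvector of $\tilde{\mathbb E}\langle g,X\rangle XX^\top$ into an $n\times n^{k-1}$ matrix $W$;
>    - choose $\tilde{\mathbb E}'\in\mathcal P$ maximizing $\tilde{\mathbb E}'\|W^\top x\|^2$.
> 4. Let $u$ be a top unit eigenvector of $\tilde{\mathbb E}'xx^\top$. Let $\hat v$ be a unit eigenvector of $\widehat{\mathcal T}u^{\otimes p-2}$ for the eigenvalue of largest modulus. Record $(\hat\lambda,\hat v)=(f(\hat v),\hat v)$ and go to step 1.

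**Problem 1.** For which ranks, and for which sizes of $\|\mathcal E\|$, can the components be found in polynomial time when neither the components nor the perturbation is random?

We show that Algorithm 1 succeeds essentially up to rank $n^{p/2}$ and noise level $n^{-(p-2)/4}$, and that both can be reached at once. For $p=3$, the published polynomial-time guarantees near rank $n^{3/2}$ that we know of assume independent random components.

**Organization.** Section 2 fixes notation and Section 3 reviews earlier work. Section 4 states and proves the main theorem. The appendix verifies some elementary rules used in the proof.

## 2. Notation

**Tensors and norms.** A $d$-way tensor $\mathcal S$ is identified with a multilinear form. For matrices $A_l$, the tensor $\mathcal S(A_1,\dots,A_d)$ is the form $(y_l)\mapsto\mathcal S(A_1y_1,\dots,A_dy_d)$. For symmetric $\mathcal S$, we write $\mathcal Sx^{\otimes j}$ for its contraction with $x$ in $j$ modes. The Frobenius norm is $\|\mathcal S\|_F$. The operator norm $\|\mathcal S\|$ is the maximum of the form over real unit vectors, and $\|\mathcal S\|_{\mathbb C}$ is its maximum modulus over complex unit vectors. Projectors are always orthogonal.

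**Kronecker powers.** The $d$-way tensor $\mathcal S^{\boxtimes j}$ is obtained from $j$ copies of $\mathcal S$ by merging corresponding modes. Thus $\mathcal S^{\boxtimes j}(y_1^{\otimes j},\dots,y_d^{\otimes j})=\mathcal S(y_1,\dots,y_d)^j$. For $I\in[r]^j$, put $v_I=v_{i_1}\otimes\dots\otimes v_{i_j}$ and $\lambda_I=\lambda_{i_1}\cdots\lambda_{i_j}$.

**Pseudo-expectations.** A pseudo-expectation of degree $D$ is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ such that $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}h^2\ge0$. It satisfies $a\ge0$ if $\tilde{\mathbb E}\,ah^2\ge0$, and $a=0$ if $\tilde{\mathbb E}\,ah=0$, for all $h$ that the degree allows. We write $a\preceq b$ when $\tilde{\mathbb E}$ satisfies $b-a\ge0$. Optimizing over such functionals is a semidefinite program of size $n^{O(D)}$.

**The constant $K$.** Put $q:=p-\alpha>2$. For unit vectors $y_1,\dots,y_p$ and $J\subseteq[r]$, Hölder's inequality gives
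$$\sum_{j\in J}\prod_{l=1}^p|\langle v_j,y_l\rangle|\le K\max_{j\in J}|\langle v_j,y_1\rangle|^\alpha.\tag{2.1}$$
Averaging the definition of $K$ over the sphere gives $r\le Kn^{q/2}$.

## 3. Review of earlier work

Our starting point is the following bound. Here $\lambda_{\min}=\min_i|\lambda_i|$ and $\kappa=\max_i|\lambda_i|/\lambda_{\min}$.

**Theorem 3.1** ([17, Theorem 4.1]). *Suppose that $v_1,\dots,v_n$ are orthonormal and that $\varepsilon=\|\mathcal E\|\le\lambda_{\min}/(50\kappa^2)$. Then constrained deflation with threshold $1/(2\kappa)$ and exactly solved subproblems recovers each $\lambda_i$ within $\varepsilon$ and each $v_i$ within $(6.2+4\kappa)\varepsilon/|\lambda_i|$, up to signs.*

Auddy and Yuan [3] later obtained sharper perturbation bounds for orthogonal decompositions. Efficient methods tolerate much less noise. For $p=3$, the power method handles arbitrary perturbations of relative size $n^{-1/2}$ [1, 21]. Unfolding loses a factor $n^{(p-2)/2}$ against the operator norm, as does the worst-case analysis of SOS in [7]. For Gaussian noise the tolerable level improves to $n^{-(p-2)/4}$, and there is evidence that it cannot be improved further [11, 12, 18].

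For overcomplete three-way tensors with random components, Ge and Ma [8] reached rank $n^{3/2}/\operatorname{polylog}n$ in quasi-polynomial time, and Ma, Shi and Steurer [15] did so in polynomial time. Wein [22] proved that low-degree polynomials fail beyond rank $n^{p/2}$ in a random model. Algebraic methods cover generic three-way tensors of rank nearly $2n$ [14] and smoothed tensors of higher order [6]. Further SOS treatments include [4, 23].

The closest deterministic result is due to Anandkumar, Ge and Janzamin [2]. Their hypotheses include incoherence and a bound of the same kind as our bound on $K$. They prove local convergence of rank-one updates for rank $o(n^{3/2})$, but their initialization takes polynomial time only for rank $O(n)$.

The analyses in [8, 15] use matrix concentration to certify that the form is small away from the components. That tool is unavailable for a fixed frame, and even certifying restricted isometry is believed to be hard [20]. See [13] for recent work on certifying moment bounds such as $K$. The proof below does not certify $K$. It uses $K$ only to bound Frobenius norms of compressed Kronecker powers of $\mathcal T$.

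## 4. Relaxed constrained deflation

**Theorem 4.1.** *For every $p\ge3$ and $\alpha\in(0,1)$ there are constants $k,L,n_0$ and $\eta>0$ with the following property. Let $n\ge n_0$, let $\mathcal T$ be as in (1.1), and let $\widehat{\mathcal T}=\mathcal T+\mathcal E$ with $\mathcal E$ symmetric. Assume*
$$\mu\le n^{-\alpha},\qquad K\le n^\eta,\qquad n^{-\eta}\le|\lambda_i|\le1,\qquad \varepsilon:=\|\mathcal E\|\le n^{-(p-2)/4-\alpha}.\tag{4.1}$$
*Put $\Delta:=K\mu^\alpha+\varepsilon$. Then Algorithm 1 stops in expected time $n^{O_{p,\alpha}(1)}$ and returns exactly $r$ pairs. After reordering, there are signs $s_i\in\{\pm1\}$ such that*
$$|\hat\lambda_i-s_i^p\lambda_i|\le2^p\Delta,\qquad\|\hat v_i-s_iv_i\|\le2\Delta/|\lambda_i|\qquad(i\in[r]).\tag{4.2}$$
*Both bounds are at most $n^{-\alpha^2/2}$.*

**Corollary 4.2.** *In Theorem 4.1, the hypothesis on $K$ may be replaced by*
$$r\le n^{(p-\alpha)/2},\qquad\Big\|\sum_{i\in J}v_iv_i^\top\Big\|\le n^{\eta/p}\quad\text{whenever }|J|\le n.$$

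*Proof.* Put $C=n^{\eta/p}$ and let $x$ be a unit vector. The $n$ largest of the numbers $\langle v_i,x\rangle^2$ sum to at most $C$, so each of the others is at most $C/n$. Hence $K\le C+r(C/n)^{q/2}\le2n^{\eta/2}\le n^\eta$ for large $n$. ∎

The second condition follows from a restricted isometry bound of order $n/\operatorname{polylog}n$, by splitting $J$ into smaller sets. The algorithm does not need to know $r$. For orthonormal components we have $\mu=0$ and $K=1$, so $\Delta=\varepsilon$. In that case (4.2) gives errors of the order in Theorem 3.1, without the factor $\kappa$ and in polynomial time, under the noise condition in (4.1).

Subsection 4.1 derives the theorem from a statement about the feasible set. Subsection 4.2 proves an interpolation inequality for general tensors, and subsection 4.3 uses it to prove that statement.

### 4.1. Proof of Theorem 4.1

Let $k$ be the least power of two with $k\ge4p/\alpha^2$, and put
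$$c_i:=\langle v_i,x\rangle,\qquad h_j:=\sum_{i=1}^rc_i^{2j}.$$
If $\eta\le1$, then $r\le n^p$. So for $j\ge k/2$, the Gram matrix of the vectors $v_i^{\otimes j}$ has norm at most $1+r\mu^j\le1+1/n$. Consequently,
$$1+1/n-h_j\ \text{ is a sum of squares modulo }\|x\|^2=1\qquad(j\ge k/2).\tag{4.3}$$

The next proposition says that every feasible pseudo-expectation is concentrated near the components.

**Proposition 4.3.** *There is an integer $L\ge2k(p+2)$, depending only on $p$ and $\alpha$, with the following property. If $n\ge L$, $0<\eta\le1/L$ and (4.1) holds, then every degree-$2L$ pseudo-expectation satisfying (1.2) has $\tilde{\mathbb E}h_{2k}\ge1-n^{-1/L}$.*

*Proof of Theorem 4.1.* Take this $L$, set $\eta=\alpha/(10L)$, and let $n$ be large. Then $\eta\le\alpha^3/10$ and $\Delta\le2n^{\eta-\alpha^2}$, which gives the last assertion of the theorem.

We argue by induction on the number of recorded pairs. Suppose that they satisfy (4.2) for distinct indices forming a set $F$. Let $U=[r]\setminus F$.

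**Feasibility.** By (2.1), $\|\widehat{\mathcal T}v_i^{\otimes p-2}-\lambda_iv_iv_i^\top\|\le\Delta$. Hence $|f(v_i)-\lambda_i|\le\Delta$ and $\|M(v_i)\|\le2\Delta\le n^{-\alpha^2/2}$, so every $v_i$ satisfies (1.2). If $i\in U$, then $v_i$ also satisfies the deflation constraints, because $\mu$ and the errors in (4.2) are $o(1)$.

**The feasible set.** Let $\tilde{\mathbb E}\in\mathcal P$ and put $\pi_i=\tilde{\mathbb E}c_i^k\ge0$. Since $c_i^2\preceq1$, the numbers $\tilde{\mathbb E}h_j$ are nonincreasing in $j$. Proposition 4.3 and (4.3) therefore give
$$\Big|\sum_i\pi_i-1\Big|\le\rho,\qquad\sum_i\tilde{\mathbb E}c_i^k(1-c_i^2)\le\sum_i\tilde{\mathbb E}c_i^k(1-c_i^{2k})\le2\rho.\tag{4.4}$$
For $i\in F$, the deflation constraint gives $c_i^2\preceq\langle x,\hat v_i\rangle^2+1/4\preceq3/4$. Thus
$$\sum_{i\in F}\pi_i\le8\rho.\tag{4.5}$$
It follows that $\mathcal P$ is empty exactly when $U$ is empty.

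We also claim that
$$\Big\|\tilde{\mathbb E}xx^\top-\sum_i\pi_iv_iv_i^\top\Big\|\le4\sqrt\rho.\tag{4.6}$$
For unit vectors $u$ and $x$,
$$\pm\big(\langle u,x\rangle^2-\langle u,v_i\rangle^2\big)\le\sqrt{1-c_i^2}\le\tfrac12\big(\sqrt\rho+(1-c_i^2)/\sqrt\rho\big).$$
The inequality between the outer terms compares two quadratic forms on the sphere, so it also holds with $\preceq$. Multiply it by $c_i^k$, sum over $i$ and apply $\tilde{\mathbb E}$. By (4.4), the right side becomes at most $2\sqrt\rho$. In addition, $|\tilde{\mathbb E}(1-h_{k/2})\langle u,x\rangle^2|\le2\rho$ by (4.3) and (4.4). This proves (4.6).

**Step 3 stops quickly.** Let $m=|U|\ge1$. The uniform distribution on $\{v_i:i\in U\}$ is feasible, so the minimizer in step 2 has $\|G\|\le2/m$, where $G=\tilde{\mathbb E}XX^\top$. We now follow the random contraction argument of Ma, Shi and Steurer [15].

By (4.4) and (4.5), the indices $i\in U$ with $\pi_i\ge1/(2m)$ have total weight at least $1/4$. One of them therefore satisfies $\tilde{\mathbb E}c_i^{3k}\ge(1-8\rho)\pi_i$. Fix this $i$, and put $b=v_i^{\otimes k}$ and $Z(g)=\tilde{\mathbb E}\langle g,X\rangle XX^\top$. The matrix $Z(b)$ is positive semidefinite, has trace $\pi_i$, and satisfies $b^\top Z(b)b\ge(1-8\rho)\pi_i$. Hence $\|Z(b)/\pi_i-bb^\top\|=o(1)$.

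For a unit vector $w$ and a matrix $B$ with $\|B\|_F=1$, the Cauchy–Schwarz inequality gives
$$\tilde{\mathbb E}\langle w,X\rangle\langle X,BX\rangle\le(w^\top Gw)^{1/2}\big(\tilde{\mathbb E}\|BX\|^2\big)^{1/2}\le\|G\|.$$
So $\|\sum_aZ(e_a)^2\|\le\|G\|^2$ for every orthonormal family $(e_a)$.

Write $g=\xi b+g'$ with $g'\perp b$, and let $\Lambda=\sqrt{2\log(4n^k)}$. A Gaussian series $\sum_ag_aZ_a$ of symmetric $N\times N$ matrices has norm at least $t$ with probability at most $2N\exp(-t^2/(2\|\sum_aZ_a^2\|))$ [19]. Thus $\|Z(g')\|\le\Lambda\|G\|\le4\Lambda\pi_i$ with probability at least $1/2$. Independently, $\xi\ge400\Lambda$ with probability $n^{-O(k)}$.

When both events occur, $\|Z(g)/(\xi\pi_i)-bb^\top\|\le0.02$. The top eigenvector then makes an angle with $b$ whose sine is at most $0.05$. Taking a partial trace gives $\|WW^\top-v_iv_i^\top\|\le0.1$. Therefore $\|W^\top v_i\|^2\ge0.9$, while $\|W^\top v_j\|^2\le0.2$ for $j\ne i$.

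The maximizer $\tilde{\mathbb E}'$ has objective value at least $\|W^\top v_i\|^2$. Let $\pi'_j$ be its weights. Since $\operatorname{tr}WW^\top=1$, (4.4) and (4.6) give $0.7\sum_{j\ne i}\pi'_j\le5\sqrt\rho$. Using them once more, we get $\|\tilde{\mathbb E}'xx^\top\|\ge1-13\sqrt\rho$. So step 3 stops after $n^{O(k)}$ trials in expectation.

**The new pair is accurate.** Whenever step 3 stops, (4.4)–(4.6) give an index $j\in U$ with $\langle u,v_j\rangle^2\ge1-33\sqrt\rho$. Thus $u$ is within $9\rho^{1/4}$ of $\pm v_j$. Write
$$\widehat{\mathcal T}u^{\otimes p-2}=\lambda'v_jv_j^\top+R,\qquad\lambda'=\lambda_j\langle u,v_j\rangle^{p-2}.$$
By (2.1) and the choice of $\eta$,
$$\|R\|\le K(\mu+9\rho^{1/4})^\alpha+\varepsilon=o(|\lambda_j|),\qquad\|Rv_j\|\le\Delta.$$
All eigenvalues except the dominant one have modulus at most $\|R\|$. Expanding $v_j$ in an eigenbasis gives $\sin\angle(\hat v,v_j)\le\|Rv_j\|/(|\lambda'|-\|R\|)$. Hence $e:=\|\hat v-s_jv_j\|\le2\Delta/|\lambda_j|$ for a suitable sign $s_j$. Finally, by (2.1),
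$$|f(\hat v)-s_j^p\lambda_j|\le\tfrac p2e^2+2^{p-1}K(\mu^\alpha+e^p)+\varepsilon\le2^p\Delta,$$
since $Ke^2\le4n^{3\eta}\Delta^2$ and $n^{3\eta}\Delta=o(1)$. This completes the induction. ∎

*Remark.* The semidefinite programs need not be solved exactly. Their feasible sets are bounded. If $U$ is nonempty, a spherical cap of inverse polynomial radius around a remaining component satisfies all the inequalities strictly. The ellipsoid method therefore finds feasible, nearly optimal points, and the thresholds above leave room for the error.

### 4.2. An interpolation inequality

Proposition 4.3 will be proved by contradiction, so we work with sequences of instances and keep track of exponents only. Fix a free ultrafilter on the positive integers and a sequence $n=n_L\to\infty$. For each $L$, let $\tilde{\mathbb E}=\tilde{\mathbb E}_L$ be a degree-$2L$ pseudo-expectation on $\mathbb R^n$ satisfying $\|x\|^2=1$.

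All numbers, matrices and tensors below are sequences indexed by $L$, with dimensions and entries bounded by a fixed power of $n$. For $a\ge0$, let
$$\operatorname{ex}(a):=\lim\frac{\log a}{\log n}\in[-\infty,\infty),$$
where the limit is taken along the ultrafilter.

A *variable* is a sequence of polynomial maps $X:\mathbb R^n\to\mathbb R^N$ whose degrees are bounded independently of $L$, with $N$ and the coefficients polynomially bounded. Any fixed computation with variables fits within degree $2L$ once $L$ is large. For $s\ge0$, define
$$\nu(X):=\sup_{m\ge1}\frac1{2m}\operatorname{ex}\big(\tilde{\mathbb E}\|X\|^{2m}\big),\qquad\omega(X):=\sup_{j,\varphi}\frac1j\,\nu\big(\langle\varphi,X^{\otimes j}\rangle\big),$$
$$\beta_s(X):=\sup_{j,P}\frac1j\Big(\nu(PX^{\otimes j})-\frac s2\operatorname{ex}(\operatorname{rank}P)\Big).$$
Here $m$ and $j$ are positive integers independent of $L$, $\varphi$ is a unit vector, and $P$ is a nonzero projector.

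Thus $\nu$ measures the length of $X$, and $\omega$ measures the largest correlation of its tensor powers with a fixed vector. The quantities $\beta_s$ interpolate between the two. The following rules are proved in the appendix.

**Lemma 4.4.**

- (a) *$\nu(X^{\otimes j})=j\nu(X)$, $\ \nu(\|X\|^2)=2\nu(X)$, and $\nu(\langle X,Y\rangle)\le\nu(X\otimes Y)\le\nu(X)+\nu(Y)$.*
- (b) *For a family with uniform bounds on degrees and coefficients, $\nu(\sum_{i\in J}X_i)\le\operatorname{ex}|J|+\sup_i\nu(X_i)$. The supremum is over all sequences of indices $i=i_L\in J_L$.*
- (c) *If $\|X\|^2\preceq a$ for a scalar variable $a$, then $\nu(X)\le\nu(a)/2$. In particular, $\nu(AX)\le\operatorname{ex}\|A\|+\nu(X)$, and $\nu(X)<\infty$.*
- (d) *$\beta_s(PX^{\otimes j})\le j\beta_s(X)$ for every projector $P$. Moreover, $\beta_0=\nu$ and $\beta_{1/2}=\omega$.*
- (e) *$\nu(\mathcal S(X_1,\dots,X_d))\le\operatorname{ex}\|\mathcal S\|_F+\sum_l\omega(X_l)$.*

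**Proposition 4.5.** *Let $\mathcal S$ be a $d$-way tensor with $d\ge2$, and let $\gamma,\gamma_1\in\mathbb R$. Suppose that for every $j$ and all nonzero projectors $P_l$,*
$$\operatorname{ex}\|\mathcal S^{\boxtimes j}(P_1,\dots,P_d)\|_F\le j\gamma+\tfrac14\sum_{l\ge1}\operatorname{ex}(\operatorname{rank}P_l),\tag{4.7}$$
$$\operatorname{ex}\|\mathcal S^{\boxtimes j}(I,P_2,\dots,P_d)\|_F\le j\gamma_1+\tfrac14\sum_{l\ge2}\operatorname{ex}(\operatorname{rank}P_l).\tag{4.8}$$
*Then, for all variables $X_l$ and all rational $s\in[0,1/2)$,*
$$\nu(\mathcal S(X_1,\dots,X_d))\le2s\gamma_1+(1-2s)\gamma+\beta_s(X_1)+\sum_{l\ge2}\nu(X_l).\tag{4.9}$$
*In particular, (4.7) alone implies*
$$\nu(\mathcal S(X_1,\dots,X_d))\le\gamma+\sum_l\nu(X_l).\tag{4.10}$$

The proof moves from $\beta_0$ to $\beta_{1/2}$ in small steps, ending where Lemma 4.4(e) applies. Each step replaces one argument by the contraction of the tensor with the other arguments, and then projects a tensor power of that contraction onto a well-chosen subspace.

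A *stage* consists of an integer $j$, a tensor $\mathcal R=\mathcal S^{\boxtimes j}(A_1,\dots,A_d)$ with $\|A_l\|\le1$, and variables $Y=(Y_1,\dots,Y_d)$ with $\nu(\mathcal R(Y))>-\infty$. Given parameters $\sigma,s_1,\dots,s_d\ge0$, its potential and its rank exponents are
$$V:=\frac1j\Big(\nu(\mathcal R(Y))-2\sigma\operatorname{ex}\|\mathcal R\|_F-\sum_l\beta_{s_l}(Y_l)\Big),\qquad r_l:=\frac1j\operatorname{ex}(\operatorname{rank}A_l).$$
These numbers are finite, and $r_l\ge0$.

**Lemma 4.6.** *Fix a mode $l$ and numbers $\delta,\zeta>0$, and suppose that $\sigma=s_l+\delta/2$. There is a new stage whose potential $V'$, computed with $s_l+\delta$ in place of $s_l$, satisfies*
$$V'\ge V+\tfrac\delta2\,r_l'-3\zeta.$$
*In the other modes, the matrices and variables are merely replaced by tensor powers, so their rank exponents do not change.*

*Proof.* Put $s'=s_l+\delta$ and $w=\nu(\mathcal R(Y))$. Unfold $\mathcal R$ along mode $l$. If $C$ is large, the singular values below $n^{-C}$ contribute a term of exponent less than $w-1$ to $\mathcal R(Y)$. The remaining singular values fall into $O(\log n)$ dyadic groups. By Lemma 4.4(b), one group contributes a term of exponent at least $w-\zeta$.

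Let $\Pi$ project onto the mode-$l$ singular vectors of this group. Let $H=\operatorname{ex}(\operatorname{rank}\Pi)$, and let $a$ be the common exponent of its singular values. Then
$$\operatorname{ex}\|\mathcal R\|_F\ge a+H/2.\tag{4.11}$$
Contract $\mathcal R$ with the $Y_i$ in all modes except $l$, apply $\Pi$, and call the resulting variable $t$. The chosen term is $\langle\Pi Y_l,t\rangle$, and $t=\Pi t$. By the definition of $\beta$,
$$w-\zeta\le\nu(\Pi Y_l)+\nu(t)\le\beta_{s_l}(Y_l)+\beta_{s'}(t)+\sigma H.\tag{4.12}$$

Choose $m$ and $P$ that nearly attain $\beta_{s'}(t)$. That is, with $b=\nu(Pt^{\otimes m})/m$ and $H'=\operatorname{ex}(\operatorname{rank}P)/m$,
$$b-s'H'/2\ge\beta_{s'}(t)-\zeta.$$
The new stage has $j'=jm$. Its tensor $\mathcal R'$ is $\mathcal R^{\boxtimes m}$ with $\Pi^{\otimes m}P$ inserted in mode $l$. Its variables are $Y_l'=Pt^{\otimes m}$ and $Y_i'=Y_i^{\otimes m}$ for $i\ne l$. Then $\mathcal R'(Y')=\|Pt^{\otimes m}\|^2$, and
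$$\nu(\mathcal R'(Y'))=2mb,\qquad\operatorname{ex}\|\mathcal R'\|_F\le m(a+H'/2),\qquad\beta_{s'}(Y_l')\le m\beta_{s'}(t).$$
The middle bound holds because the unfolding of $\mathcal R'$ has norm exponent at most $ma$ and rank at most $\operatorname{rank}P$. Using (4.12) and then (4.11), we obtain
$$\begin{aligned}\frac1m\Big(\nu(\mathcal R'(Y'))-2\sigma\operatorname{ex}\|\mathcal R'\|_F-\beta_{s'}(Y'_l)\Big)&\ge\beta_{s'}(t)+(s'-\sigma)H'-2\sigma a-2\zeta\\&\ge w-\beta_{s_l}(Y_l)-2\sigma\operatorname{ex}\|\mathcal R\|_F+\tfrac\delta2H'-3\zeta.\end{aligned}$$
In the other modes, $\beta_{s_i}(Y_i')\le m\beta_{s_i}(Y_i)$. Dividing by $j$ and using $r_l'\le H'/j$ finishes the proof. ∎

*Proof of Proposition 4.5.* We may assume that $w=\nu(\mathcal S(X_1,\dots,X_d))>-\infty$. Choose $\delta=1/(2N)$ with $N$ and $s/\delta$ integers. Begin with $j=1$, $\mathcal R=\mathcal S$ and $Y=X$, and with parameters $\sigma=\delta/2$, $s_1=s$ and $s_l=0$ for $l\ge2$. The initial potential is
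$$V_0=w-\delta\operatorname{ex}\|\mathcal S\|_F-\beta_s(X_1)-\sum_{l\ge2}\nu(X_l).$$

We carry out rounds $i=0,\dots,N-1$. Round $i$ begins with $\sigma=(i+\frac12)\delta$ and applies Lemma 4.6 once to each *active* mode. Modes $2,\dots,d$ are always active, and mode 1 is active when $i\delta\ge s$. Every active mode has $s_l=i\delta$ at the start of the round, as the lemma requires. These steps increase the potential by at least
$$\tfrac\delta2\sum_{l\text{ active}}r_l-3d\zeta,$$
where the $r_l$ refer to the stage at the end of the round.

Replacing each $A_l$ by the projector onto its range cannot decrease the Frobenius norm. Also, $A_1=I$ as long as mode 1 is inactive. So at the end of the round, (4.7) or (4.8) gives
$$\frac1j\operatorname{ex}\|\mathcal R\|_F\le\gamma_*+\tfrac14\sum_{l\text{ active}}r_l,$$
where $\gamma_*=\gamma$ if mode 1 is active and $\gamma_*=\gamma_1$ otherwise.

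We now raise $\sigma$ by $\delta$. This costs at most $2\delta\gamma_*+\frac\delta2\sum_{l\text{ active}}r_l$. The rank terms cancel, so the whole round loses at most $2\delta\gamma_*+3d\zeta$. In the last round we raise $\sigma$ by only $\delta/2$, and lose at most $\delta\gamma+3d\zeta$.

At the end, $\sigma=s_1=\dots=s_d=1/2$. The potential is then nonpositive by Lemma 4.4(d) and (e). Therefore
$$V_0\le2s\gamma_1+(1-2s-\delta)\gamma+3dN\zeta.$$
Letting $\zeta\to0$ and then $\delta\to0$ proves (4.9). Finally, (4.7) implies (4.8) for some finite $\gamma_1$, so the case $s=0$ gives (4.10). ∎

### 4.3. Proof of Proposition 4.3

Suppose that the proposition fails. Then every $L\ge2k(p+2)$ has a counterexample with $n\ge L$ and $\eta\le1/L$. We apply subsection 4.2 to this sequence. Note that $\operatorname{ex}(n^\eta)=\operatorname{ex}K=0$.

We first bound the perturbation. This uses a theorem of Guo, Yao and Zhou [9, Theorem 1], who also credit independent work of Nilsson. Applied to rank-one operators, it states that every real tensor $\mathcal E$ satisfies
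$$\|\mathcal E^{\boxtimes2j}\|_{\mathbb C}=\|\mathcal E^{\boxtimes2}\|_{\mathbb C}^{\,j}\qquad(j\ge1).\tag{4.13}$$
The noiseless case does not need this result.

**Lemma 4.7.** *For all variables $X_l$, we have $\nu(\mathcal E(X_1,\dots,X_p))\le-\alpha+\sum_l\nu(X_l)$. In particular, $\nu(\mathcal Ex^{\otimes p-1})\le-\alpha$.*

*Proof.* Write $p$ unit vectors in $\mathbb C^n\otimes\mathbb C^n$ in singular value form, as $\sum_a\sigma^l_a\,u^l_a\otimes w^l_a$ for $l\in[p]$. The modulus of $\mathcal E^{\boxtimes2}$ at these vectors is at most
$$\sum_{a_1,\dots,a_p}\sigma^1_{a_1}\cdots\sigma^p_{a_p}N_{a_1\dots a_p},\qquad N_{a_1\dots a_p}=\tfrac12|\mathcal E(u^1_{a_1},\dots,u^p_{a_p})|^2+\tfrac12|\mathcal E(w^1_{a_1},\dots,w^p_{a_p})|^2.$$
For fixed $a_3,\dots,a_p$, the matrix $N$ has row and column sums at most $\|\mathcal E\|_{\mathbb C}^2\le4^p\varepsilon^2$. Its operator norm obeys the same bound. Since $\sum_a\sigma_a^l\le\sqrt n$, we get $\|\mathcal E^{\boxtimes2}\|_{\mathbb C}\le4^pn^{(p-2)/2}\varepsilon^2\le4^pn^{-2\alpha}$.

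Regard each projector $P_l$ as a vector of length $\sqrt{\operatorname{rank}P_l}$. Then $\|\mathcal E^{\boxtimes j}(P_1,\dots,P_p)\|_F^2$ is the value of $\mathcal E^{\boxtimes2j}$ at these vectors. By (4.13), condition (4.7) holds with $\gamma=-\alpha$, and (4.10) gives the first claim. For the second, take $X_1=\mathcal Ex^{\otimes p-1}$ and $X_l=x$ for $l\ge2$. This yields $2\nu(X_1)\le-\alpha+\nu(X_1)$. ∎

Next we treat the signal. Since $q\ge2$, the bound defining $K$ tensorizes [5]:
$$\sum_{I\in[r]^j}|\langle v_I,\varphi\rangle|^q\le K^j\|\varphi\|^q.\tag{4.14}$$
Indeed, write $\varphi=\sum_ae_a\otimes\varphi_a$. The left side is at most $K\sum_{J\in[r]^{j-1}}(\sum_a\langle v_J,\varphi_a\rangle^2)^{q/2}$, and Minkowski's inequality and induction give (4.14).

Apply (4.14) with $2j$ factors to a projector $P$, regarded as a vector. It shows that the array $(\langle v_I,Pv_J\rangle)_{I,J}$ has $\ell_q$ norm at most $K^{2j/q}\sqrt{\operatorname{rank}P}$. Its entries have modulus at most 1. Moreover, for $\mathcal S=\sum_Iu_Iv_I^{\otimes d}$,
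$$\|\mathcal S(P_1,\dots,P_d)\|_F^2=\sum_{I,J}u_Iu_J\prod_{l=1}^d\langle v_I,P_lv_J\rangle.\tag{4.15}$$
Take $\mathcal S=\mathcal T^{\boxtimes j}$. Bound the modulus of the first inner product by its $(1-\alpha)$-th power, and use Hölder's inequality with $(1-\alpha)+(p-1)=q$. This gives
$$\operatorname{ex}\|\mathcal T^{\boxtimes j}(P_1,\dots,P_p)\|_F\le\frac{1-\alpha}4\operatorname{ex}(\operatorname{rank}P_1)+\frac14\sum_{l\ge2}\operatorname{ex}(\operatorname{rank}P_l).\tag{4.16}$$

**Lemma 4.8.** *Let $(u_I)_{I\in[r]^j}$ satisfy $\operatorname{ex}\|u\|_q\le0$ and $\|u\|_\infty\le n^{-z}$, and let $\nu(X_l)\le0$ for $l\in[p-1]$. Then*
$$\nu\Big(\sum_Iu_I\prod_{l=1}^{p-1}\langle v_I,X_l\rangle\Big)\le-\alpha z.$$

*Proof.* Use (4.15) with $d=p-1$, the bound $|u_Iu_J|\le n^{-2\alpha z}|u_Iu_J|^{1-\alpha}$, and the same Hölder inequality. The calculation applies equally to all Kronecker powers. Thus (4.7) holds with $\gamma=-\alpha z$, and (4.10) gives the claim. ∎

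The next lemma replaces the matrix concentration argument used for random components. It says that a variable with small correlation with every component has a small image under $\mathcal T$.

**Lemma 4.9.** *Let $\nu(X)\le0$ and $\tau>0$. Suppose that $\nu(\langle v_i,X\rangle)\le-\tau$ for every sequence of indices $i$. Then $t:=\mathcal TX^{\otimes p-1}$ satisfies $\nu(t)<0$.*

*Proof.* We first show that $\omega(t)<0$. For a unit vector $\varphi\in(\mathbb R^n)^{\otimes j}$,
$$\langle\varphi,t^{\otimes j}\rangle=\sum_Iu_I\langle v_I,X^{\otimes j}\rangle^{p-1},\qquad u_I=\lambda_I\langle v_I,\varphi\rangle.$$
By (4.14), the number of indices with $|u_I|>n^{-j\tau/p}$ has exponent at most $j\tau$. Each corresponding term has $\nu\le-(p-1)j\tau$, so their sum has $\nu\le-j\tau$. By Lemma 4.8, the remaining terms sum to a variable with $\nu\le-\alpha j\tau/p$. Hence
$$\beta_{1/2}(t)=\omega(t)\le-\alpha\tau/p<0.\tag{4.17}$$

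Now suppose that $\nu(t)\ge0$. Since $t$ takes values in $\mathbb R^n$, we have $\beta_s(t)\ge-s/2$. Fix a rational $s\in(0,1/4]$ and $\zeta>0$. Choose $m$ and $P$ such that
$$b-sH/2\ge\beta_s(t)-\zeta,\qquad\text{where }b=\frac{\nu(Pt^{\otimes m})}m,\quad H=\frac{\operatorname{ex}(\operatorname{rank}P)}m.\tag{4.18}$$
Apply Proposition 4.5 to $\mathcal S=\mathcal T^{\boxtimes m}(P,I,\dots,I)$, with $X_1=Pt^{\otimes m}$ and $X_l=X^{\otimes m}$ for $l\ge2$. By (4.16), we may take $\gamma=0$ and $\gamma_1=m(1-\alpha)H/4$. The value of $\mathcal S$ at these variables is $\|Pt^{\otimes m}\|^2$. After division by $m$, (4.9) and Lemma 4.4(d) give
$$2b\le(1-\alpha)sH/2+\beta_s(t).$$
Combining this with (4.18) yields
$$(1+\alpha)sH/2\le-\beta_s(t)+2\zeta.$$

The same $P$ is a candidate in the definition of $\beta_{2s}(t)$, so $\beta_{2s}(t)\ge b-sH\ge\beta_s(t)-\zeta-sH/2$. Letting $\zeta\to0$, we obtain
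$$\beta_{2s}(t)\ge\chi\,\beta_s(t),\qquad\chi:=1+\frac1{1+\alpha}<2.$$
Iterating from $s=2^{-N-1}$ gives $\beta_{1/2}(t)\ge-\chi^N2^{-N-2}$ for every $N$. Thus $\beta_{1/2}(t)\ge0$, which contradicts (4.17). ∎

*Completion of the proof of Proposition 4.3.* Put $\tau=\alpha^2/4$. We draw two consequences from (1.2). The constraint on $f$ gives $\|Y\|^2\preceq4n^{2\eta}\|fY\|^2$, so
$$\nu(Y)\le\nu(fY)\quad\text{for every variable }Y.\tag{4.19}$$
The trace constraint gives $\nu(M^k)\le-k\tau$, where matrices carry the Frobenius norm. If $\nu(y)\le0$, then $2\nu(M^jy)=\nu(\langle y,M^{2j}y\rangle)\le\nu(M^{2j}y)$. Since $k$ is a power of two, it follows that
$$\nu(My)\le\nu(M^ky)/k\le-\tau.\tag{4.20}$$

Fix any sequence of indices $i$, and put $c=c_i$. Write $a\approx b$ when $\nu(a-b)\le-\tau$. The coefficients $u_j=\lambda_j\langle v_i,v_j\rangle$ for $j\ne i$, with $u_i=0$, satisfy Lemma 4.8 with $z=\alpha$. Together with Lemma 4.7 and (4.20), this gives
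$$fc\approx\widehat{\mathcal T}(v_i,x,\dots,x)\approx\lambda_ic^{p-1},\qquad fc^2\approx\widehat{\mathcal T}(v_i,v_i,x,\dots,x)\approx\lambda_ic^{p-2}.$$
Multiply the second relation by $c$, subtract it from the first, and use (4.19). The result is
$$\nu\big(c(1-c^2)\big)\le-\tau.\tag{4.21}$$

Let $a:=1+1/n-h_{2k}$. By (4.3), $a=\|Y\|^2$ on the sphere for a variable $Y$ with $\nu(Y)\le0$. Moreover,
$$\|cY\|^2\preceq c^2(1-c^{4k})+1/n.$$
The polynomial $c^2(1-c^{4k})$ equals $c(1-c^2)$ times a fixed polynomial in $c$. So (4.21) and Lemma 4.4(c) give $\nu(cY)\le-\tau/2$, and hence $\nu(ca)\le-\tau/2$.

This holds for every sequence $i$. Lemma 4.9 therefore applies to $X=ax$ and gives $\nu(a^{p-1}\mathcal Tx^{\otimes p-1})<0$. On the sphere,
$$fx=\mathcal Tx^{\otimes p-1}+\mathcal Ex^{\otimes p-1}-Mx.$$
By Lemma 4.7 and (4.20), it follows that $\nu(a^{p-1}fx)<0$. Then (4.19) gives $\nu(a)<0$, so $\operatorname{ex}(\tilde{\mathbb E}a)<0$.

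However, the $L$-th counterexample has $\tilde{\mathbb E}a\ge n^{-1/L}$, so $\operatorname{ex}(\tilde{\mathbb E}a)\ge0$. This contradiction proves the proposition. ∎

## 5. Conclusion

Constrained deflation, applied to a relaxation of constant degree, decomposes incoherent tensors under a deterministic moment condition. It reaches the exponents $p/2$ for the rank and $(p-2)/4$ for the noise. Random components and suitably scaled Gaussian noise satisfy our hypotheses with high probability. Improving either exponent would therefore beat the conjectured thresholds for random instances [11, 22]. This is evidence of optimality rather than an unconditional lower bound.

The result has two limitations. The degree $L$ comes from a limiting argument and is not explicit, so the theorem does not provide a practical solver. Also, for nonorthogonal components the error bound contains the term $K\mu^\alpha$ even when $\mathcal E=0$, so we prove polynomially accurate recovery rather than exact recovery. It would be useful to know how small the degree can be, and which further deterministic conditions let a local method remove the remaining error.

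## Appendix A. Proof of Lemma 4.4

Apply the Cauchy–Schwarz inequality to the positive semidefinite form $(a,b)\mapsto\tilde{\mathbb E}\|X\|^{2m-2}ab$. It shows that the moments $\tilde{\mathbb E}\|X\|^{2m}$ are log-convex in $m$. So the terms in the definition of $\nu$ are nondecreasing, and we may let $m\to\infty$ through powers of two.

We also use the following observation. If $\|X\|^2\preceq\|Y\|^2$, then $\tilde{\mathbb E}\|X\|^{2m}\le\tilde{\mathbb E}\|Y\|^{2m}$, by replacing one factor at a time.

(a) The equalities follow from the monotonicity just proved. The inequalities follow from $\langle X,Y\rangle^2\preceq\|X\|^2\|Y\|^2$ and the Cauchy–Schwarz inequality.

(b) If $m$ is a power of two, repeated use of $(\sum_{i\in J}a_i)^2\preceq|J|\sum_ia_i^2$ gives
$$\Big\|\sum_iX_i\Big\|^{2m}\preceq|J|^{2m-1}\sum_i\|X_i\|^{2m}.$$
For each $L$, choose the index with the largest moment, and take exponents.

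(c) For real $z>\nu(a)$, we have $a\preceq n^{-z}a^2+n^z=\|Y\|^2$, where $Y=(n^{-z/2}a,\,n^{z/2})$. By (b), $\nu(Y)\le z/2$. Now let $z$ decrease to $\nu(a)$. The bound for $AX$ follows from $\|AX\|^2\preceq\|A\|^2\|X\|^2$. Every variable is a sum of boundedly many linear images of the vectors $x^{\otimes j}$, so $\nu(X)<\infty$.

(d) Let $Q$ be a projector applied to $(PX^{\otimes j})^{\otimes m}$. Choose a projector $Q'$ of the same rank whose range contains the range of $P^{\otimes m}Q$. Then $QP^{\otimes m}=QP^{\otimes m}Q'$, so
$$\nu\big(Q(PX^{\otimes j})^{\otimes m}\big)\le\nu(Q'X^{\otimes jm}).$$
This proves the first claim. The equality $\beta_0=\nu$ is immediate, and rank-one projectors give $\beta_{1/2}\ge\omega$. Conversely,
$$\|PX^{\otimes j}\|^2=\sqrt{\operatorname{rank}P}\;\langle\varphi,X^{\otimes2j}\rangle,$$
where $\varphi$ is the unit vector proportional to $P$. Hence $\nu(PX^{\otimes j})-\frac14\operatorname{ex}(\operatorname{rank}P)\le j\omega(X)$.

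(e) For even $j$,
$$\tilde{\mathbb E}\,\mathcal S(X_1,\dots,X_d)^j\le\|\mathcal S\|_F^j\,\|\mathcal M\|_F,\qquad\mathcal M=\tilde{\mathbb E}\bigotimes_lX_l^{\otimes j}.$$
The product functional $\tilde{\mathbb E}\otimes\tilde{\mathbb E}$ in $(x,x')$ is nonnegative on squares, because its moment matrix is a Kronecker product of positive semidefinite matrices. Put $R_l=\langle X_l(x),X_l(x')\rangle$, and let $D\ge d$ be a power of two. Repeated use of the Cauchy–Schwarz inequality gives
$$\|\mathcal M\|_F^2=(\tilde{\mathbb E}\otimes\tilde{\mathbb E})\prod_lR_l^j\le\prod_l\big((\tilde{\mathbb E}\otimes\tilde{\mathbb E})R_l^{jD}\big)^{1/D}=\prod_l\big\|\tilde{\mathbb E}X_l^{\otimes jD}\big\|^{2/D}.$$
In the definition of $\omega$, take $\varphi$ proportional to the vector $\tilde{\mathbb E}X_l^{\otimes jD}$. This gives $\operatorname{ex}\|\tilde{\mathbb E}X_l^{\otimes jD}\|\le jD\,\omega(X_l)$. Therefore $\operatorname{ex}\|\mathcal M\|_F\le j\sum_l\omega(X_l)$, and (e) follows. ∎
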